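\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{times}
\usepackage[margin=1in]{geometry}

\def\R{\mathbb R}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\pa{\partial}
\def\eps{\varepsilon}
\def\C{\mathcal C}
\def\E{\mathcal E}
\def\rr{\mathsf r}
\def\zz{\mathsf z}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title{Nonlinear instability of the Lane-Emden stars: blow-up in finite or infinite time for the Euler-Poisson system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Lane-Emden stars are nonlinearly unstable as classical solutions of the three-dimensional gravitational Euler-Poisson system for every adiabatic exponent $\frac43<\gamma<2$, although in this range they are spectrally stable and minimize the energy. An arbitrarily small, smooth, compactly supported swirl leads either to breakdown in finite time or to unbounded vortex stretching at an algebraic rate. If the solution is global and the star stays bounded, the vorticity grows at least like $t^{1/2}$ and the enstrophy is unbounded. The underlying estimates hold for data of any size and show that a star carrying such a swirl can stay regular for all time only by expanding. The proof uses a monotone circulation functional which is carried by a material ring and does not see the pressure, the gravitational field, or the vacuum boundary.
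\end{abstract}

\tableofcontents

\section{Introduction}

We consider a Newtonian star, modelled as an inviscid gas which moves in its own gravitational field and is surrounded by vacuum. The unknowns are the density $\rho$, the velocity $u$, the gravitational potential $\Phi$, and the bounded region $\Omega(t)\subset\R^3$ occupied by the gas. They solve the free boundary Euler-Poisson system
\begin{subequations}\label{E:EP}
\begin{alignat}{2}
\pa_t\rho+\dv(\rho u)&=0&&\quad\text{in }\Omega(t);\\
\rho(\pa_tu+u\cdot\nabla u)+\nabla p&=-\rho\nabla\Phi&&\quad\text{in }\Omega(t);\\
\Delta\Phi=4\pi\rho,\quad \lim_{|x|\to\infty}\Phi&=0&&\quad\text{in }\R^3;\\
p=0,\quad \mathcal V_{\pa\Omega(t)}&=u\cdot n&&\quad\text{on }\pa\Omega(t);\\
(\rho,u,\Omega)|_{t=0}&=(\rho_0,u_0,\Omega_0).&&
\end{alignat}
\end{subequations}
Here $n$ is the outer unit normal and $\mathcal V_{\pa\Omega(t)}$ is the normal speed of the boundary. The pressure $p$ and the enthalpy $h$ are given by
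\be\label{E:EOS}
p=\rho^\gamma,\qquad h=\frac{\gamma}{\gamma-1}\rho^{\gamma-1},\qquad 1<\gamma<2 .
\ee
Classical solutions conserve the mass $M=\int\rho\,dx$ and the energy
\be\label{E:ENERGY}
E=\frac12\int\rho|u|^2\,dx+\E(\rho),\qquad
\E(\rho):=\frac1{\gamma-1}\int\rho^\gamma\,dx-\frac12\iint\frac{\rho(x)\rho(y)}{|x-y|}\,dx\,dy .
\ee

For $\frac65<\gamma<2$ the system has radial, compactly supported equilibria $(\rho_*,0)$, the Lane-Emden stars~\cite{Ch}. We use the scaling symmetry to assume that $\{\rho_*>0\}$ is the unit ball $B$. Their stability changes at the mass-critical exponent $\gamma=\frac43$. For $\frac65<\gamma<\frac43$ there is a growing radial mode~\cite{Lin}, and Jang~\cite{Jang} proved nonlinear instability; see~\cite{LinWu} for recent extensions. For $\gamma=\frac43$ the equilibrium is a limit of the expanding and collapsing stars of Goldreich and Weber~\cite{GoWe}. For $\frac43<\gamma<2$ there are no growing modes, radial or otherwise~\cite{Lin,JaMak,LinZeng}, and $\rho_*$ minimizes $\E$ at fixed mass. Rein~\cite{Rein} deduced that solutions which start near $(\rho_*,0)$ remain near its translates in an energy distance for as long as they exist; see also~\cite{LuSm,LWZ}.

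The energy distance controls no derivatives, so it cannot be used to continue a classical solution. In their work on the stability of the expanding Goldreich-Weber stars, Had\v zi\'c and Jang~\cite{HJ} singled out the problem of proving or disproving the full nonlinear stability of the Lane-Emden stars with $\frac43<\gamma<2$. The global existence results of~\cite{HJ,HJ2,HJL} do not bear on this problem, because they rely on the expansion of the star, at the rate $t^{2/3}$ or $t$. In this article we answer the three-dimensional question in the negative, for every $\gamma$ in this range.

\subsection{Swirling perturbations}

Let $(r,\theta,z)$ be cylindrical coordinates, $z=x_3$, and write $u=u^re_r+u^\theta e_\theta+u^ze_z$. Let $\mathcal G$ be the group generated by the rotations about the $z$-axis and the reflection $z\mapsto-z$. A scalar $f$ and a vector field $u$ are called \emph{symmetric} if $f(Ox)=f(x)$ and $u(Ox)=Ou(x)$ for all $O\in\mathcal G$. We refer to $\{z=0\}$ as the equatorial plane. The specific angular momentum, the vorticity, and the radius of the star are
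\[
\Gamma:=ru^\theta=x_1u_2-x_2u_1,\qquad \omega:=\curl u,\qquad R(t):=\sup_{x\in\Omega(t)}|x| .
\]
All norms $\|\cdot\|_q$ are taken in $L^q(\Omega(t))$.

\begin{definition}[Swirl fields]\label{D:SWIRL}
A \emph{swirl field} is a vector field $v=f(r,z)e_\theta\in C_c^\infty(B\setminus\{r=0\})$ such that $f$ is even in $z$ and $f(\cdot,0)\not\equiv0$.
\end{definition}

We perturb the Lane-Emden star by setting
\be\label{E:DATA}
\Omega_0=B,\qquad\rho_0=\rho_*,\qquad u_0=\eps v ,\qquad 0<\eps\le1 .
\ee
The density and the boundary are left unchanged, and the perturbation is $O(\eps)$ in every $C^N$ norm. Since $\dv(\rho_*v)=0$, it is a \emph{stationary} solution of the linearized Eulerian system. The instability described below is therefore a nonlinear effect.

\subsection{Main results}

\begin{theorem}[Instability of the Lane-Emden stars -- {\em informal statement}]\label{T:INF1}
Let $\frac43<\gamma<2$, let $v$ be any swirl field, and let $\eps>0$ be small. Either the classical solution with data~\eqref{E:DATA} breaks down in finite time, or it is global and
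\[
\sup_{[0,t]}\big(\|\omega\|_\infty+\|\omega/\rho\|_\infty\big)\gtrsim\eps(\eps t)^{1/6}\qquad\text{for large }t .
\]
If it is global and the star stays bounded, then for large $t$
\[
\sup_{[0,t]}\|\omega\|_\infty\gtrsim\eps(\eps t)^{1/2},\qquad \sup_{[0,t]}\|\omega\|_2^2\gtrsim\eps^2\log(\eps t).
\]
If the meridians of the free boundary also have bounded length, the velocity has no modulus of continuity that is uniform in time.
\end{theorem}

The precise statement is Theorem~\ref{T:LE}.

\begin{remark}
Every notion of stability in a norm that controls the size of the star and the $L^2$ norm of the vorticity is ruled out, however strong the norm in which the perturbation is assumed to be small. Modulating the equilibrium does not help, since the quantities above become unbounded. By Rein's theorem the same solutions stay close to the equilibrium in the energy distance.
\end{remark}

Most of the estimates behind Theorem~\ref{T:INF1} use neither the smallness of the data nor the equilibrium. They give our second result.

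\begin{theorem}[Expansion or loss of regularity -- {\em informal statement}]\label{T:INF2}
Consider symmetric data of any size for which $|\Gamma|$ has a strict local maximum in the meridional half-plane at an interior equatorial point. If the classical solution exists on $[0,T)$ and the rescaled vorticity $R^2\|\omega\|_\infty$ remains bounded, then
\be\label{E:EXPAND}
\int_0^T\frac{dt}{R(t)^2}<\infty .
\ee
\end{theorem}

The precise statement is Theorem~\ref{T:GENERAL}. The hypothesis can be arranged by an arbitrarily small perturbation of \emph{any} radial data. Condition~\eqref{E:EXPAND} with $T=\infty$ holds for both rates of expansion treated in~\cite{HJ}, and it fails for every star that stays bounded. We also show that rotating stars are unstable unless they satisfy the strict Rayleigh criterion (Corollary~\ref{C:ROT}), and that growth by any prescribed amount persists for open sets of data without symmetry (Corollary~\ref{C:NOSYM}).

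\begin{remark}[What is not proved]
We do not decide whether the singularity forms in finite or in infinite time. The mechanism is vortical. It says nothing about radial or irrotational perturbations, and in particular it does not address the formation of shocks from small radial data, which is also raised in~\cite{HJ}.
\end{remark}

\section{Lagrangian formulation}

\subsection{Physical vacuum and classical solutions}

Let $\Omega_0$ be a bounded domain with $C^2$ boundary. We assume that the initial enthalpy $h_0\in C^1(\overline{\Omega_0})$ is positive in $\Omega_0$ and vanishes on $\pa\Omega_0$.

\begin{definition}[Classical and regular solutions]\label{D:SOL}
A \emph{classical solution} on $[0,T)$, $0<T\le\infty$, is given by a flow map $\eta\in C^2([0,T)\times\overline{\Omega_0})$ with $\eta(0,x)=x$ and $\pa_t\eta(0,x)=u_0(x)$, such that each $\eta(t,\cdot)$ is injective, $J:=\det D\eta>0$, and
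\be\label{E:NEWTON}
\pa_t^2\eta=-(\nabla Q)\circ\eta,\qquad Q:=h+\Phi .
\ee
Here $\Omega(t)=\eta(t,\Omega_0)$, $u\circ\eta=\pa_t\eta$, $\rho\circ\eta=\rho_0/J$, and $\rho=0$ outside $\Omega(t)$. The solution is \emph{symmetric} if $\rho_0$ and all the maps $\eta(t,\cdot)$ are symmetric. It is \emph{regular} if $u$ and $h$ are $C^2$ in $(t,x)$ up to the boundary and the physical vacuum condition $\pa_nh<0$ holds on $\pa\Omega(t)$.
\end{definition}

The enthalpy of a Lane-Emden star is $C^3$ up to the boundary and satisfies the physical vacuum condition. For the local existence theory under this condition we refer to~\cite{CoSh,JaMa,IfTa} for the Euler equations and to~\cite{GuLei,LXZ} for the Euler-Poisson system. We do not use it: our estimates apply to any solution on its interval of existence. We do use uniqueness, in order to propagate the symmetry.

\begin{proposition}[Uniqueness]\label{P:UNIQUE}
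A regular solution and a classical solution on $[0,T)$ with the same data coincide. In particular, a regular solution with symmetric data is symmetric.
\end{proposition}

A result of this type is due to Luo, Xin, and Zeng~\cite{LXZ}. We give a proof for our class of solutions in Appendix~\ref{A:A}.

\subsection{Symmetric solutions and swirl rings}\label{S:RINGS}

Let $\eta$ be a symmetric classical solution. Since $\eta(t,\cdot)$ is injective and commutes with $\mathcal G$, a particle lies on the axis, or in the equatorial plane, at time $t$ if and only if it does so initially. By continuity in $t$ the sign of $z$ is preserved as well. Moreover $\eta(t,0)=u(t,0)=0$ if $0\in\Omega_0$. Let
\[
\Sigma(t):=\{(r,z):r>0,\ (r,0,z)\in\Omega(t)\}
\]
be the meridional section, and for $(a,b)\in\Sigma(0)$ write
\[
\eta(t,a,0,b)=(\rr\cos\Theta,\ \rr\sin\Theta,\ \zz),\qquad X:=(\rr,\zz).
\]
Then $J=\frac{\rr}{a}\det DX$, so $X(t,\cdot):\Sigma(0)\to\Sigma(t)$ is an orientation preserving $C^2$ diffeomorphism. As $Q$ is symmetric, \eqref{E:NEWTON} becomes
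\be\label{E:MERIDIONAL}
\rr^2\dot\Theta=\Gamma\circ X=\Gamma_0,\qquad
\ddot\rr=\frac{\Gamma_0^2}{\rr^3}-(\pa_rQ)\circ X,\qquad
\ddot\zz=-(\pa_zQ)\circ X .
\ee
The components of the vorticity are
\be\label{E:VORT}
\omega^r=-\frac{\pa_z\Gamma}{r},\qquad\omega^\theta=\pa_zu^r-\pa_ru^z,\qquad\omega^z=\frac{\pa_r\Gamma}{r}.
\ee
In particular $|\nabla\Gamma|\le r|\omega|$.

\begin{definition}[Swirl ring]\label{D:RING}
Symmetric data contain a \emph{swirl ring} if, for some $s>0$ and one choice of the sign, the set $\{x\in\Omega_0:\pm\Gamma_0(x)>s\}$ has a connected component $D_0$ which meets the equatorial plane and satisfies $\overline{D_0}\subset\Omega_0$.
\end{definition}

The reflection $x_2\mapsto-x_2$ preserves the equations and reverses $\Gamma$, so we always take the sign $+$. The set $D_0$ is invariant under $\mathcal G$, and its closure does not meet the axis. We put
\[
\sigma_0:=(\Gamma_0-s)\mathbf 1_{D_0},\qquad \bar\kappa:=\max\sigma_0,\qquad\kappa:=\max_{\{z=0\}}\sigma_0=\sigma_0(x_*)>0,
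\]
where $x_*$ is an equatorial point. Let $D_0'$ be the component of $\{\sigma_0>\kappa/2\}$ containing $x_*$, and let $m:=\int_{D_0'}\rho_0\,dx>0$. The existence of a swirl ring is an open condition on symmetric data. Indeed, if $\Gamma_0$ is changed by less than $\kappa/4$ in $L^\infty$, the component of the superlevel set at height $s+\kappa/2$ that contains $x_*$ stays inside $D_0$.

\subsection{Nonlinear instability}

Below, a set written as $\{\cdots\}$ consists of the times $t\in[0,T)$ at which the stated conditions hold, and $|\{\cdots\}|$ is its Lebesgue measure.

\subsubsection{Solutions of arbitrary size}

We measure the solution by the quantities
\[
\mathcal W(t):=R^2\|\omega\|_\infty,\qquad\mathcal Z(t):=R\|\omega\|_2^2,\qquad\mathcal P(t):=R^{3(\gamma-1)}\int\rho^\gamma\,dx .
\]
They do not change when the gas is dilated with its mass and vorticity frozen in.

\begin{theorem}[Expansion or loss of regularity]\label{T:GENERAL}
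Consider a symmetric classical solution on $[0,T)$ whose data contain a swirl ring. Then for all $K,K'>0$,
\begin{align}
\int_{\{\mathcal W\le K\}}\frac{dt}{R^2}&\le\frac{5\bar\kappa}{s\kappa^3}\,K^2,\label{E:MAIN1}\\
\int_{\{\mathcal Z\le K,\ \mathcal P\le K'\}}\frac{dt}{R^2}&\le\frac{3K}{s\kappa^2}\Big(\frac{K'}{m^\gamma}\Big)^{\frac1{2\gamma-2}}e^{4K/\kappa^2}.\label{E:MAIN2}
\end{align}
\end{theorem}

When $\Omega_0=B$ we denote by $L(t)$ the length of the meridian of $\pa\Omega(t)$ between the equator and the north pole. A \emph{modulus of continuity} is a nondecreasing function $\mu:[0,\infty)\to[0,\infty)$ with $\mu(0+)=0$. We say that $u(t)$ has modulus $\mu$ if $|u(t,x)-u(t,y)|\le\mu(|x-y|)$ for all $x,y\in\overline{\Omega(t)}$.

\begin{theorem}[Loss of equicontinuity]\label{T:MODULUS}
Consider a symmetric classical solution on $[0,T)$ with $\Omega_0=B$, $\Gamma_0=0$ on $\pa B$, and $\kappa_*:=\max_{\{z=0\}}|\Gamma_0|>0$. Let $K>0$, let $\mu$ be a modulus of continuity, and choose $\delta>0$ with $\mu(\delta)\le\kappa_*/(2K)$. Then
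\be\label{E:MAIN3}
\big|\{L\le K,\ u\text{ has modulus }\mu\}\big|\le\frac{24K^4\mu(K)}{\delta\kappa_*^2}.
\ee
If $T=\infty$ and $L+\|u\|_\infty$ is bounded, then
\be\label{E:SHEET}
\int_0^\infty\|u^\theta(t,\cdot,0)\|_{L^2(dr)}^2\,dt<\infty,\qquad\inf_{t\ge0}\|u^\theta(t,\cdot,0)\|_{L^\infty}>0,\qquad\int_0^\infty\frac{dt}{\|\omega\|_\infty}<\infty .
\ee
\end{theorem}

The first two statements in~\eqref{E:SHEET} say that the equatorial swirl keeps its amplitude while it is squeezed, for most times, into a set of vanishing length.

\subsubsection{Steady stars}

We write $[u]_\alpha$ for the $C^{0,\alpha}$ seminorm of $u(t)$ on $\overline{\Omega(t)}$.

\begin{theorem}[Nonlinear instability of the Lane-Emden stars]\label{T:LE}
Let $\frac65<\gamma<2$, let $v$ be a swirl field, and let $K\ge1$, $0<\alpha\le1$. There exist $C,\eps_0>0$, with $\eps_0$ depending only on $\gamma$ and $v$, such that the following holds for every $A\ge1$ and every regular solution, or symmetric classical solution, on $[0,T)$ with data~\eqref{E:DATA}:
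\begin{align}
\big|\{R\le K,\ \|\omega\|_\infty\le\eps A\}\big|&\le C\eps^{-1}A^2,\label{E:LE1}\\
\big|\{L\le K,\ [u]_\alpha\le\eps A\}\big|&\le C\eps^{-1}A^{1+1/\alpha}.\label{E:LE2}
\end{align}
If $\frac43<\gamma<2$, then also
\begin{align}
\big|\{R\le K,\ \|\omega\|_2^2\le\eps^2A\}\big|&\le C\eps^{-1}e^{CA},\label{E:LE3}\\
\big|\{\|\omega\|_\infty+\|\omega/\rho\|_\infty\le\eps A\}\big|&\le C\eps^{-1}A^6\qquad\text{for }\eps\le\eps_0.\label{E:LE4}
\end{align}
\end{theorem}

\begin{remark}
Theorem~\ref{T:INF1} follows by choosing $A$ so that the right-hand side equals $t/2$, and by using Theorem~\ref{T:MODULUS} for its last assertion. The lower bounds thus hold on at least half of the interval $[0,t]$. More is true: the solution spends only a finite total time in any set on which the radius and the enstrophy are bounded. Estimate~\eqref{E:LE4} makes no assumption on the behavior of the free boundary.
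\end{remark}

A steady rotating star has the velocity $r^{-1}j(r)e_\theta$, where $j$ is the specific angular momentum~\cite{AuBe,LuSm}. Rayleigh's criterion~\cite{Ra} requires $(j^2)'>0$; its role in the linear theory of stars is analyzed in~\cite{LinWang}.

\begin{corollary}[Rotating stars]\label{C:ROT}
Let $(\rho_0,\bar u_0)$ be symmetric data with $\bar\Gamma_0=j(r)$. Assume that, for some $r_1>0$, the disc $\{z=0,\ r\le r_1\}$ lies in $\Omega_0$ and $(j^2)'(r_1)\le0$. Then there are symmetric fields $v_k\to0$ in $C_c^\infty(\Omega_0)$ such that no regular solution with data $(\rho_0,\bar u_0+v_k)$ is global with $R+\|\omega\|_\infty$ bounded.
\end{corollary}

Finally, we remove the symmetry at the price of fixing the size of the growth. We say that a regular solution is \emph{$K$-controlled} on $[0,T]$ if $(h,u)$ extends to functions $(H,U)$ on $[0,T]\times\R^3$ whose partial derivatives of order at most three are bounded by $K$, with
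\[
\Omega(t)=\{H(t,\cdot)>0\}\subset\{|x|\le K\},\qquad|H|+|\nabla H|\ge K^{-1}.
\]
The Lane-Emden star itself is $K$-controlled on every interval if $K$ is large.

\begin{corollary}[Data without symmetry]\label{C:NOSYM}
Let $\frac65<\gamma<2$, let $v$ be a swirl field, and let $K\ge1$, $0<\eps\le1$. There exist $T\le C(K,v)\eps^{-3}$ and $\delta>0$ such that no solution with data $(\rho_*,u_0)$, $\|u_0-\eps v\|_{L^\infty(B)}<\delta$, is $K$-controlled on $[0,T]$.
\end{corollary}

\subsection{Comments and methodology}

The classical singularities of compressible flow are acoustic~\cite{Si}. In a bounded star sound waves are reflected by the vacuum boundary again and again, and it is hard to tell whether they steepen. Vorticity blow-up has been constructed for compressible flow by means of implosions~\cite{CCSV}, which are far from any equilibrium. For the incompressible Euler equations, blow-up in finite time from smooth data has recently been obtained by delicate multiscale constructions; see~\cite{ABC,Zh} and the references there. Those results concern specially constructed data and do not apply to~\eqref{E:EP}. Our conclusion is weaker, since it allows the blow-up time to be infinite, but it holds for every swirl field.

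The mechanism can be seen on a level curve of $\Gamma$ which leaves the equatorial plane at a radius $r_-$ and returns to it at a radius $r_+>r_-$. The two equatorial circles carry the same angular momentum, so they turn with the different angular velocities $\Gamma/r_-^2>\Gamma/r_+^2$. By symmetry they cannot leave the plane, and hence they cannot change places. The vortex lines joining them are therefore wound up in the same direction for all time. The winding can slow down only if $r_+-r_-$ becomes small, which also makes the vorticity large, or if both radii become large.

We quantify this by the functional
\be\label{E:C}
\C(t):=-\iint_{z>0}\sigma\,\omega^\theta\,dr\,dz,\qquad\sigma(t,\cdot):=\sigma_0\circ\eta(t,\cdot)^{-1},
\ee
which turns out to be strictly increasing. The idea of using a reflection symmetry to make an integral of the vorticity monotone is due to Kiselev, Park, and Yao~\cite{KPY}, whose paper is the closest earlier work. They treat the incompressible Boussinesq equations on a torus and a strip, and the axisymmetric incompressible Euler equations between two fixed cylinders. Our exponent $\frac12$ arises in the same way as in their theorem on the torus. Small scale creation for two-dimensional incompressible flows with a free boundary is studied in~\cite{HLY,Tu}.

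In a star the domain moves, the density degenerates, and the meridional flow does not preserve area. The material weight $\sigma$ in~\eqref{E:C} removes these difficulties: the derivative of $\C$ involves only the swirl on the equatorial plane. For this reason~\eqref{E:MAIN1} and Theorem~\ref{T:MODULUS} hold with the same proofs for any barotropic pressure law, such as that of a white dwarf. Two further arguments are needed. To reach the enstrophy we combine conservation of mass with a logarithmic capacity estimate of Courant-Lebesgue type. To remove all assumptions on the boundary in~\eqref{E:LE4}, we use the variational stability of the star. It prevents the ring from escaping, and so it is one of the causes of the growth.

Section~\ref{S:GENERAL} contains the monotonicity formulas and the proofs of Theorems~\ref{T:GENERAL} and~\ref{T:MODULUS}. Theorem~\ref{T:LE} and the corollaries are proved in Section~\ref{S:STEADY}. Uniqueness is proved in the Appendix.

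\section{Expansion or loss of regularity}\label{S:GENERAL}

In Sections~\ref{S:MONO}--\ref{S:PROOFGENERAL} we fix a symmetric classical solution whose data contain a swirl ring. By~\eqref{E:MERIDIONAL},
\[
\sigma=(\Gamma-s)\mathbf 1_{D(t)},\qquad D(t):=\eta(t,D_0).
\]
Since $\Gamma=s$ on $\pa D(t)$, the function $\sigma(t,\cdot)$ is Lipschitz, with compact support in $\Omega(t)\setminus\{r=0\}$. We regard it as a function on the whole $(r,z)$-plane, equal to zero for $r\le0$. By~\eqref{E:VORT},
\be\label{E:GRAD}
|\pa_r\sigma|\le r|\omega^z|\,\mathbf 1_{D(t)},\qquad|\nabla\sigma|\le r|\omega|\,\mathbf 1_{D(t)}\qquad\text{almost everywhere},
\ee
and the first bound also holds almost everywhere on the line $z=0$. The particle $\eta(t,x_*)$ lies in the equatorial plane at some radius $r_*(t)\le R(t)$, and $\sigma(t,r_*,0)=\kappa$. We denote by $S(t)$ the meridional section of $D'(t):=\eta(t,D_0')$. It is connected, it contains $(r_*,0)$, and $\sigma>\kappa/2$ on it. The gas in $D'(t)$ has mass $m$.

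\subsection{The monotonicity formula}\label{S:MONO}

\begin{lemma}[Monotonicity]\label{L:MONO}
The functional~\eqref{E:C} is continuously differentiable, and
\be\label{E:MONO}
\dot\C(t)=\int_0^\infty\Big(s\sigma^2+\frac23\sigma^3\Big)(t,r,0)\,\frac{dr}{r^3}.
\ee
\end{lemma}

\begin{proof}
Consider on $\Sigma(0)$ the one-form
\[
\beta(t):=\dot\rr\,d\rr+\dot\zz\,d\zz=X^*(u^r\,dr+u^z\,dz),
\]
whose coefficients are $C^1$ in $(t,a,b)$. By~\eqref{E:MERIDIONAL},
\be\label{E:KELVIN}
\pa_t\beta=d\Big(\frac12|\dot X|^2-Q\circ X\Big)+\Gamma_0^2\,\rr^{-3}\,d\rr .
\ee
We integrate in time and take the exterior derivative. The first term on the right is the differential of a $C^1$ function, so it drops out in the sense of distributions. We obtain the identity of continuous two-forms
\be\label{E:DBETA}
d\beta(t)-d\beta(0)=\int_0^td(\Gamma_0^2)\wedge\rr^{-3}\,d\rr\;dt' .
\ee
By~\eqref{E:VORT}, $d\beta=X^*(-\omega^\theta\,dr\wedge dz)$. The map $X$ preserves the orientation and the upper half-plane, so $\C=\int_{b>0}\sigma_0\,d\beta$. We multiply~\eqref{E:DBETA} by $\sigma_0$, integrate over $b>0$, differentiate in time, and return to the variables $(r,z)$:
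\[
\dot\C=\int_{z>0}\sigma\,d(\Gamma^2)\wedge r^{-3}dr=-\iint_{z>0}\sigma\,\pa_z(\Gamma^2)\,\frac{dr\,dz}{r^3}.
\]
The function $s\sigma^2+\frac23\sigma^3$ is $C^1$ and compactly supported, and its $z$-derivative is $2\sigma(s+\sigma)\pa_z\sigma=\sigma\,\pa_z(\Gamma^2)$. Integration in $z$ gives~\eqref{E:MONO}.
\end{proof}

We use monotonicity through the following observation.

\begin{lemma}\label{L:TIME}
Let $F\in C^1([0,T))$ be nondecreasing, and let $I\subset[0,T)$ be a measurable set on which $|F|\le N$. Then $\int_I\dot F\,dt\le2N$.
\end{lemma}

\begin{proof}
For $t_1<t_2$ in $I$ we have $\int_{I\cap[t_1,t_2]}\dot F\,dt\le F(t_2)-F(t_1)\le2N$. Let $t_1\to\inf I$ and $t_2\to\sup I$.
\end{proof}

All sets of times considered below are closed in $[0,T)$, because the quantities defining them are lower semicontinuous in $t$, as one sees by pulling them back to $\Omega_0$.

\subsection{Estimates for the functional}

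\begin{lemma}[Bounds in terms of the maximum of the vorticity]\label{L:INFTY}
At every time,
\be\label{E:INFTY}
|\C|\le\frac\pi4\bar\kappa\,\mathcal W,\qquad\dot\C\ge\frac{s\kappa^3}{3r_*^4\|\omega\|_\infty}\ge\frac{s\kappa^3}{3R^2\mathcal W}.
\ee
\end{lemma}

\begin{proof}
The domain of integration in~\eqref{E:C} lies in a quarter disc of radius $R$, which gives the first bound. On the line $z=0$ we have, by~\eqref{E:GRAD},
\[
\kappa^3=3\int_0^{r_*}\sigma^2\pa_r\sigma\,dr\le3\|\omega\|_\infty\int_0^{r_*}\sigma^2r\,dr\le3r_*^4\|\omega\|_\infty\int_0^\infty\sigma^2\frac{dr}{r^3}.
\]
The second bound now follows from~\eqref{E:MONO}.
\end{proof}

\begin{lemma}[Bounds in terms of the enstrophy]\label{L:TWO}
At every time,
\be\label{E:TWO}
|\C|\le\frac{\mathcal Z}{16\pi},\qquad\dot\C\ge\frac{s\kappa^2}{16\sqrt2\,\pi R^2}\Big(\frac{m^\gamma}{\mathcal P}\Big)^{\frac1{2\gamma-2}}e^{-4\mathcal Z/\kappa^2}.
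\ee
\end{lemma}

\begin{proof}
{\em Step 1: The upper bound.}
For fixed $z$, the Cauchy-Schwarz inequality gives $\sigma(r,z)^2\le\frac{r^2}2\int_0^R|\pa_r\sigma|^2\,\frac{dr'}{r'}$. Hence, by~\eqref{E:GRAD} and symmetry,
\[
\iint_{z>0}\frac{\sigma^2}{r}\,dr\,dz\le\frac{R^2}4\iint_{z>0}\frac{|\pa_r\sigma|^2}{r}\,dr\,dz\le\frac{R^2}{4}\cdot\frac{\|\omega^z\|_2^2}{4\pi}.
\]
Since the integral of $|\omega^\theta|^2r$ over $\Sigma(t)\cap\{z>0\}$ equals $\|\omega^\theta\|_2^2/4\pi$, we get
\[
|\C|\le\frac R{8\pi}\|\omega^z\|_2\|\omega^\theta\|_2\le\frac{\mathcal Z}{16\pi}.
\]

{\em Step 2: The ring cannot be small.}
Let $q_*:=(r_*,0)$ and $d:=\sup_{q\in S(t)}|q-q_*|$. Then $|D'(t)|\le2\pi R\cdot\pi d^2$. By H\"older's inequality, $m^\gamma\le|D'(t)|^{\gamma-1}\int\rho^\gamma\,dx$. Therefore
\be\label{E:DIAM}
d\ge\frac R{\sqrt2\,\pi}\Big(\frac{m^\gamma}{\mathcal P}\Big)^{\frac1{2\gamma-2}}.
\ee

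{\em Step 3: The equatorial trace of the ring cannot be small.}
Let
\[
F:=\{\lambda>0:\sigma(t,r_*+\lambda,0)>\kappa/4\},\qquad\ell:=|F|>0 .
\]
For $\lambda\in(0,d)\setminus F$ consider the circle $|q-q_*|=\lambda$. It meets the connected set $S(t)$, where $\sigma>\kappa/2$, and it passes through $(r_*+\lambda,0)$, where $\sigma\le\kappa/4$. The variation of $\sigma$ around the circle is thus at least $\kappa/2$. By the Cauchy-Schwarz inequality, for almost every such $\lambda$,
\[
\int_{|q-q_*|=\lambda}|\nabla\sigma|^2\,dl\ge\frac{\kappa^2}{8\pi\lambda}.
\]
If $\ell<d$, we integrate in $\lambda$ and use that $1/\lambda$ is decreasing. Together with~\eqref{E:GRAD} this gives
\[
\frac{\kappa^2}{8\pi}\log\frac d\ell\le\iint|\nabla\sigma|^2\,dr\,dz\le R\iint_{\Sigma(t)}|\omega|^2r\,dr\,dz=\frac{\mathcal Z}{2\pi}.
\]
So $\ell\ge d\,e^{-4\mathcal Z/\kappa^2}$, and this is trivially true when $\ell\ge d$. Finally, \eqref{E:MONO} gives $\dot\C\ge s(\kappa/4)^2\ell R^{-3}$, and we insert~\eqref{E:DIAM}.
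\end{proof}

\subsection{Proof of Theorem~\ref{T:GENERAL}}\label{S:PROOFGENERAL}

On $I=\{\mathcal W\le K\}$, Lemma~\ref{L:INFTY} gives $|\C|\le\frac\pi4\bar\kappa K$ and $\dot\C\ge s\kappa^3/(3KR^2)$. By Lemma~\ref{L:TIME},
\[
\frac{s\kappa^3}{3K}\int_I\frac{dt}{R^2}\le\frac\pi2\bar\kappa K,
\]
which implies~\eqref{E:MAIN1}. In the same way, Lemmas~\ref{L:TWO} and~\ref{L:TIME} give~\eqref{E:MAIN2}, with the constant $2\sqrt2$ in place of $3$.\qed

\subsection{Proof of Theorem~\ref{T:MODULUS}}

Here we use a circulation along the boundary of the upper meridional section, which involves no derivative of $u$. Let $\Lambda_0$ be the curve which runs from $(1,0,0)$ to $(0,0,1)$ along the quarter circle in the plane $x_2=0$, and then down the axis to the origin. Let $\Lambda(t):=\eta(t,\Lambda_0)$. Since $\Gamma_0=0$ on $\pa B$, the particles on the quarter circle stay in the half-plane $\theta=0$. They trace out the meridian of length $L(t)$, which ends at the equatorial radius $r_e(t)$.

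A point $(r,z)$ of this meridian is at distance at least $r$ from the pole and at least $|z|$ from the equator. Thus $r+|z|\le L$, and consequently $R\le L$. We define
\[
\mathcal K(t):=\int_0^{r_e(t)}u^r(t,r,0)\,dr+\int_{\Lambda(t)}u\cdot dx,\qquad\text{so that}\qquad|\mathcal K|\le3L\|u\|_\infty .
\]

{\em Step 1: Monotonicity.}
By~\eqref{E:NEWTON}, as in the proof of Kelvin's theorem,
\[
\frac d{dt}\int_{\Lambda(t)}u\cdot dx=\Big(\frac12|u|^2-Q\Big)(t,0)-\Big(\frac12|u|^2-Q\Big)(t,r_e,0,0).
\]
For the first integral in $\mathcal K$ we integrate~\eqref{E:KELVIN} in time and over $\{b=0,\ a_0<a<1\}$, and let $a_0\to0$. The limit is justified because $|u^r|+|u^\theta|\le Cr$ locally in time. We find
\[
\frac d{dt}\int_0^{r_e}u^r\,dr=\Big[\frac12(u^r)^2-Q\Big]_{r=0}^{r=r_e}+\int_0^{r_e}\frac{\Gamma^2}{r^3}\,dr .
\]
At the origin $u=0$, and at $(r_e,0,0)$ we have $u^\theta=u^z=0$. The endpoint terms therefore cancel, and
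\be\label{E:KDOT}
\dot{\mathcal K}=\int_0^{r_e}\frac{\Gamma^2}{r^3}(t,r,0)\,dr=\int_0^{r_e}(u^\theta)^2(t,r,0)\,\frac{dr}r\ge0 .
\ee

{\em Step 2: Proof of~\eqref{E:MAIN3}.}
Let $t$ be a time at which $L\le K$ and $u$ has modulus $\mu$. Since $u(t,0)=0$, we have $\|u\|_\infty\le\mu(K)$ and $|\mathcal K|\le3K\mu(K)$. The maximum of $|\Gamma|$ on the equatorial plane is conserved, so there is $r_0<r_e$ with
\[
|u^\theta(t,r_0,0)|=\kappa_*/r_0\ge\kappa_*/K .
\]
On the positive $x_1$-axis $u^\theta=u_2$. Hence $|u^\theta|\ge\kappa_*/(2K)$ on $[r_0,r_0+\delta]\cap[0,r_e]$. As $u^\theta$ vanishes at $r_e$, this forces $r_0+\delta<r_e$. By~\eqref{E:KDOT}, $\dot{\mathcal K}\ge\delta\kappa_*^2/(4K^3)$, and Lemma~\ref{L:TIME} gives~\eqref{E:MAIN3}.

{\em Step 3: Proof of~\eqref{E:SHEET}.}
Now $\mathcal K$ is bounded, so $\dot{\mathcal K}\in L^1(0,\infty)$. The first claim follows from~\eqref{E:KDOT} and $r_e\le L$. The second follows from $|u^\theta(t,r_0,0)|\ge\kappa_*/L$. For the third, we argue as in Lemma~\ref{L:INFTY}, with $|\Gamma|$ in place of $\sigma$, to get $\kappa_*^3\le3L^4\|\omega\|_\infty\dot{\mathcal K}$.\qed

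\section{Nonlinear instability of steady stars}\label{S:STEADY}

Let $v=fe_\theta$ be a swirl field, and let $2\kappa_0:=\max_r|rf(r,0)|>0$. After a reflection we may assume that this value is taken by $rf$ at an equatorial point $x_*$. The data~\eqref{E:DATA} then contain a swirl ring: we take $s=\eps\kappa_0$ and let $D_0$ be the component of $\{rf>\kappa_0\}$ containing $x_*$. With this choice
\be\label{E:PARAM}
s=\kappa=\eps\kappa_0,\qquad\kappa_*=2\eps\kappa_0,\qquad\bar\kappa\le\eps\|rf\|_{L^\infty},
\ee
and $m$ does not depend on $\eps$. By Proposition~\ref{P:UNIQUE} we only need to consider symmetric classical solutions. Constants in this section are independent of $\eps$, $A$, and $t$.

\subsection{Consequences of the variational stability}

We use the following known fact.

\begin{proposition}[\cite{AuBe,Rein}; see also~\cite{LWZ}]\label{P:MIN}
Let $\frac43<\gamma<2$ and $M=\int\rho_*\,dx$. Then $\E(\rho)\ge\E(\rho_*)$ for every nonnegative $\rho\in L^1\cap L^\gamma(\R^3)$ of mass $M$.
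\end{proposition}

Spreading out any density shows that $\E(\rho_*)<0$. The next lemma is a simple instance of the splitting argument in concentration-compactness, adapted to axial symmetry.

\begin{lemma}[The ring cannot escape]\label{L:CONF}
Let $\frac43<\gamma<2$. A symmetric classical solution with data~\eqref{E:DATA} satisfies
\be\label{E:APRIORI}
\int\rho|u|^2\,dx\le C\eps^2,\qquad\int\rho^\gamma\,dx\le C .
\ee
Moreover, there are $\eps_0,R_1>0$, depending only on $\gamma$ and $v$, such that for $\eps\le\eps_0$ and all $t$,
\be\label{E:CONF}
\int_{\{r>R_1\}}\rho\,dx<m .
\ee
\end{lemma}

\begin{proof}
Conservation of energy reads
\be\label{E:EXCESS}
\frac12\int\rho|u|^2\,dx+\big(\E(\rho)-\E(\rho_*)\big)=\frac{\eps^2}2\int\rho_*|v|^2\,dx,
\ee
and both terms on the left are nonnegative by Proposition~\ref{P:MIN}. This gives the first bound in~\eqref{E:APRIORI}. By the Hardy-Littlewood-Sobolev and H\"older inequalities, the double integral in~\eqref{E:ENERGY} is at most $C(\int\rho^\gamma)^{1/(3\gamma-3)}$. The exponent is less than one, so the upper bound on $\E(\rho)$ gives the second bound.

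Write $\rho=\rho_1+\rho_2$ with $\rho_2=\rho\mathbf 1_{\{r>R_1\}}$, and let $m_2=\int\rho_2\,dx$ and $\vartheta=1-m_2/M$. We claim that
\be\label{E:SUBADD}
\E(\rho_1)\ge\vartheta\,\E(\rho_*).
\ee
This is clear if $\vartheta=0$. Otherwise $\tilde\rho(x):=\rho_1(\vartheta^{1/3}x)$ has mass $M$. Passing from $\rho_1$ to $\tilde\rho$ multiplies the first integral in $\E$ by $\vartheta^{-1}$ and the second by $\vartheta^{-5/3}\ge\vartheta^{-1}$. Hence $\E(\rho_*)\le\E(\tilde\rho)\le\vartheta^{-1}\E(\rho_1)$, which is~\eqref{E:SUBADD}. Since
\[
\E(\rho)\ge\E(\rho_1)-\mathcal I,\qquad\mathcal I:=\iint\frac{\rho_2(x)\rho(y)}{|x-y|}\,dx\,dy,
\]
we conclude from~\eqref{E:EXCESS} that
\be\label{E:M2}
\frac{m_2}M|\E(\rho_*)|\le C\eps^2+\mathcal I .
\ee

To estimate $\mathcal I$ we fix $0<\lambda<1$ and split the integral into three parts. Let $q=\frac\gamma{2\gamma-2}\in(1,2)$. By Young's inequality, the region $|x-y|<\lambda$ contributes at most
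\[
\|\rho\|_\gamma^2\,\big\||x|^{-1}\big\|_{L^q(|x|<\lambda)}\le C\lambda^{3/q-1}.
\]
The region $|x-y|>1/\lambda$ contributes at most $\lambda M^2$. If $N\ge2$ is an integer and $R_1\ge N/\lambda$, then a ball of radius $1/\lambda$ centered in $\{r>R_1\}$ has $N$ disjoint rotated copies. By axial symmetry it contains mass at most $M/N$, so the remaining region contributes at most $M^2/(\lambda N)$. We choose first $\lambda$ small, then $N$ and $R_1$ large, and finally $\eps_0$ small. Then~\eqref{E:M2} gives $m_2<m$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:LE}}

{\em Step 1: Proof of~\eqref{E:LE1}--\eqref{E:LE3}.}
On the set in~\eqref{E:LE1} we have $\mathcal W\le K^2\eps A$ and $R^{-2}\ge K^{-2}$. By~\eqref{E:MAIN1} and~\eqref{E:PARAM} its measure is at most
\[
K^2\cdot\frac{5\bar\kappa}{s\kappa^3}\,K^4\eps^2A^2\le C\eps^{-1}A^2 .
\]
Estimate~\eqref{E:LE2} is~\eqref{E:MAIN3} with $\mu(d)=\eps Ad^\alpha$ and $\delta=(\kappa_0/KA)^{1/\alpha}$. On the set in~\eqref{E:LE3} we have $\mathcal Z\le K\eps^2A$, and $\mathcal P\le C$ by~\eqref{E:APRIORI}. By~\eqref{E:MAIN2} its measure is at most $C\eps^{-1}A\,e^{4KA/\kappa_0^2}\le C\eps^{-1}e^{CA}$.

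{\em Step 2: Proof of~\eqref{E:LE4}.}
Let $\eps\le\eps_0$, and let $t$ be a time at which $\|\omega\|_\infty+\|\omega/\rho\|_\infty\le\eps A$. On $D(t)$ we have $r|u|\ge\Gamma>s$, that is, $r^{-1}\le|u|/s$. Hence, by~\eqref{E:PARAM} and~\eqref{E:APRIORI},
\be\label{E:CUP}
|\C|\le\frac1{4\pi}\int\frac{\sigma|\omega|}r\,dx\le\frac{\bar\kappa\,\eps A}{4\pi s}\int\rho|u|\,dx\le C\eps^2A .
\ee

Next we bound $r_*$. The gas in $D'(t)$ has mass $m$, so by~\eqref{E:CONF} the section $S(t)$ contains a point with $r\le R_1$. It is connected and contains $(r_*,0)$. If $r_*>R_1$, every vertical line with $R_1<r<r_*$ therefore meets $S(t)$, and the variation of $\sigma$ along this line is at least $\kappa$. By~\eqref{E:GRAD},
\[
\kappa(r_*-R_1)\le\iint|\pa_z\sigma|\,dr\,dz\le\frac1{2\pi}\int_{\Omega(t)}|\omega|\,dx\le\frac{\eps AM}{2\pi}.
\]
In either case $r_*\le CA$. Lemma~\ref{L:INFTY} now gives
\be\label{E:CLOW}
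\dot\C\ge\frac{s\kappa^3}{3r_*^4\,\eps A}\ge c\,\eps^3A^{-5}
\ee
for some $c>0$. Estimates~\eqref{E:CUP} and~\eqref{E:CLOW} and Lemma~\ref{L:TIME} imply~\eqref{E:LE4}.\qed

\subsection{Proof of Corollary~\ref{C:ROT}}

After a reflection we may assume that $j(r_1)\ge0$ and $j'(r_1)\le0$. Choose $\delta>0$ so that the cylinder $\{r\le r_1+2\delta,\ |z|\le2\delta\}$ lies in $\Omega_0$. Fix $g\in C_c^\infty((0,r_1+\delta))$ with $g(r_1)=1$ and $g'(r_1)=-1$, and an even $\chi\in C_c^\infty((-2\delta,2\delta))$ equal to $1$ on $[-\delta,\delta]$.

The function $j_k:=j+g/k$ satisfies $j_k(0)=0<j_k(r_1)$ and $j_k'(r_1)<0$. Its maximum $\bar\jmath_k>0$ over $[0,r_1]$ is thus attained at some $r_k\in(0,r_1)$. Let $g_k\in C_c^\infty((0,r_1)\times(-\delta,\delta))$ be even in $z$, with $g_k(r_k,0)>0$ and $\|r^{-1}g_ke_\theta\|_{C^k}\le1/k$. Set
\[
v_k:=r^{-1}\big(k^{-1}g(r)\chi(z)+g_k(r,z)\big)e_\theta .
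\]
Then $v_k\to0$ in $C_c^\infty(\Omega_0)$. The specific angular momentum of $\bar u_0+v_k$ is at most $\bar\jmath_k$ on the boundary of the cylinder $\{r<r_1,\ |z|<\delta\}$, and it exceeds $\bar\jmath_k$ at $(r_k,0)$. The data therefore contain a swirl ring, with $s=\bar\jmath_k+\frac12g_k(r_k,0)$. A regular solution is symmetric by Proposition~\ref{P:UNIQUE}. If it were global with $R+\|\omega\|_\infty$ bounded, the left-hand side of~\eqref{E:MAIN1} would be infinite for large $K$.\qed

\subsection{Proof of Corollary~\ref{C:NOSYM}}

Let $T$ be twice the right-hand side of~\eqref{E:LE1} with $A=4K/\eps$. Suppose that no $\delta$ has the stated property. Then there are $K$-controlled solutions on $[0,T]$, with extensions $(H_k,U_k)$, whose initial density is $\rho_*$ and whose initial velocities converge uniformly to $\eps v$.

Along a subsequence, $(H_k,U_k)\to(H,U)$ in $C^2_{\rm loc}([0,T]\times\R^3)$. The flows $\eta_k$ of $U_k$ converge locally in $C^1$ to the flow $\eta$ of $U$, which is of class $C^2$. The densities converge uniformly and have uniformly bounded supports, so the gravitational fields converge uniformly.

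For $x\in B$ we have $H_k\circ\eta_k=h_0J_k^{1-\gamma}$, and for $x\notin B$ we have $H_k\circ\eta_k\le0$. Both relations pass to the limit, so $\{H(t,\cdot)>0\}=\eta(t,B)$. Equation~\eqref{E:NEWTON} and the bound $|H|+|\nabla H|\ge K^{-1}$ pass to the limit as well. Thus $\eta$ is a regular solution with data~\eqref{E:DATA}. It satisfies $R\le K$ and $\|\omega\|_\infty\le4K=\eps A$ on all of $[0,T)$, which contradicts~\eqref{E:LE1}.\qed

\appendix

\section{Uniqueness of regular solutions}\label{A:A}

We prove Proposition~\ref{P:UNIQUE} by the relative energy method~\cite{Da}, extending the regular solution across the vacuum boundary in the spirit of~\cite{LXZ}. Let $(\bar\rho,\bar u,\bar\Omega)$ be the regular solution and $(\rho,u,\Omega)$ the classical one. We work on a compact interval $[0,T']\subset[0,T)$, and constants may depend on both solutions.

Extend $\bar u$ and $\bar h$ to $C^2$ functions $U$ and $H$ on $[0,T']\times\R^3$ which are bounded together with their derivatives. Let $d$ denote the distance to $\bar\Omega(t)$. By the physical vacuum condition, any extension $H$ satisfies $H\le-cd$ for small $d>0$. Gluing it to the constant $-1$ with a cutoff, we may assume that
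\[
H\le-c\min(1,d)\qquad\text{outside }\bar\Omega(t).
\]
Write $H_\pm:=\max(\pm H,0)$. Since $\bar\rho$ is Lipschitz and compactly supported, $\nabla\bar\Phi$ is bounded and Lipschitz in $x$. The residuals
\[
\mathcal R_1:=\pa_tH+U\cdot\nabla H+(\gamma-1)H\dv U,\qquad\mathcal R_2:=\pa_tU+U\cdot\nabla U+\nabla H+\nabla\bar\Phi
\]
are therefore bounded and Lipschitz in $x$, and they vanish on $\bar\Omega(t)$. It follows that
\be\label{E:RES}
|\mathcal R_1|+|\mathcal R_2|^2\le CH_- .
\ee

Let $P(\rho):=\rho^\gamma/(\gamma-1)$ and $w:=u-U$, and define
\[
\mathcal H:=\int\Big(\frac12\rho|w|^2+e\Big)dx,\qquad e:=P(\rho)-H\rho+\bar\rho^\gamma .
\]
We have $P'(\bar\rho)=H_+$, and $P''$ is bounded below on bounded sets because $\gamma<2$. Hence
\be\label{E:COER}
e=P(\rho)-P(\bar\rho)-P'(\bar\rho)(\rho-\bar\rho)+H_-\rho\ge c(\rho-\bar\rho)^2+H_-\rho .
\ee

With $D_t=\pa_t+u\cdot\nabla$ we have $\frac d{dt}\int\rho\phi=\int\rho D_t\phi$ for $\phi\in C^1$, and
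\[
D_tw=-\nabla(h-H)-\nabla(\Phi-\bar\Phi)-\mathcal R_2-w\cdot\nabla U .
\]
Moreover $\rho\nabla h=\nabla p$, the pressure $p=(\gamma-1)P(\rho)$ vanishes on $\pa\Omega(t)$, and
\begin{gather*}
\frac d{dt}\int P(\rho)=-\int p\dv u,\qquad\frac d{dt}\int\bar\rho^\gamma=-(\gamma-1)\int\bar\rho^\gamma\dv U,\\
\frac d{dt}\int H\rho=\int\rho\big(\mathcal R_1-(\gamma-1)H\dv U+w\cdot\nabla H\big).
\end{gather*}
Combining these identities, we obtain
\[
\dot{\mathcal H}=-\int\rho\,w\cdot(w\cdot\nabla U)-(\gamma-1)\int e\dv U-\int\rho\,(\mathcal R_1+w\cdot\mathcal R_2)-\int\rho\,w\cdot\nabla(\Phi-\bar\Phi).
\]
The first three terms are bounded by $C\mathcal H$, by~\eqref{E:RES} and~\eqref{E:COER}. The densities are bounded and have bounded supports, so
\[
\|\nabla(\Phi-\bar\Phi)\|_{L^2(\R^3)}\le C\|\rho-\bar\rho\|_{L^{6/5}(\R^3)}\le C\|\rho-\bar\rho\|_{L^2(\R^3)}\le C\mathcal H^{1/2},
\]
and the last term is bounded by $C\mathcal H$ too. Since $\mathcal H(0)=0$, Gronwall's inequality gives $\mathcal H\equiv0$. Thus $\rho=\bar\rho$, $\Omega=\bar\Omega$, and $u=\bar u$. The two flow maps coincide because both are flows of the Lipschitz field $U$.

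If the data are symmetric and $O\in\mathcal G$, then $O^{-1}\eta(t,Ox)$ is a regular solution with the same data as $\eta$. Hence it equals $\eta$, and the solution is symmetric.\qed

\end{document}
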